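\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{claim}[lem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_p}
\newcommand{\FF}[1]{\mathbb F_p[\![#1]\!]}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathrm H}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}

\title{Profinite detection of free products in virtually special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a virtually compact special group, or a finitely generated residually finite fundamental group of a graph of virtually free groups with virtually cyclic edge groups. We prove that $G$ is a non-trivial free product whenever $\widehat G$ is a non-trivial free profinite product, and that a separable subgroup is a free factor whenever its closure is one. This removes the LERF hypothesis from a theorem of Jaikin-Zapirain, Souza and Zalesski and proves their conjecture on limit groups. As applications of the method, we prove their Baby Remeslennikov Conjecture and show that free groups are profinitely rigid among virtually compact special groups and among residually finite one-relator groups.
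\end{abstract}

\maketitle

\section{Introduction}

A free decomposition $G=A*B$ of a finitely generated residually finite group induces a decomposition $\widehat G=\widehat A\amalg\widehat B$ of its profinite completion. It is not known whether a free decomposition of $\widehat G$ forces one of $G$. The problem is closely tied to Remeslennikov's question of whether free groups are determined by their finite quotients.

Positive answers are known for virtually free groups \cite{BPZ,GJ} and for closed orientable $3$-manifold groups \cite{WZ}. Let $\mathcal C$ be the class of fundamental groups of graphs of virtually free groups with virtually cyclic edge groups. Jaikin-Zapirain, Souza and Zalesski \cite[Thms. 1.1 and 7.1]{JSZ} recently gave a positive answer for the finitely generated LERF groups in $\mathcal C$ and for the limit groups of the first level. They left open whether residual finiteness can replace LERF, and conjectured that the result holds for all limit groups. Their proof uses Wilton's surface subgroups \cite{Wi18}, whose construction requires cyclic edge groups. Our main result settles both questions and allows arbitrary hierarchies of hyperplanes.

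\begin{teo}\label{main}
Let $G$ be a finitely generated group that is either
\begin{enumerate}[(a)]
\item virtually compact special, or
\item residually finite and in $\mathcal C$.
\end{enumerate}
If $\widehat G$ is a non-trivial free profinite product, then $G$ is a non-trivial free product.
\end{teo}

No hyperbolicity is assumed in (a). This class contains the cocompactly cubulated hyperbolic groups \cite{Ag}, the one-relator groups with torsion and the limit groups \cite{Ws21}. In particular, we obtain \cite[Conj. 2]{JSZ}.

\begin{cor}\label{limit}
The profinite completion of a one-ended limit group is not a non-trivial free profinite product.
\end{cor}

Theorem~\ref{main} follows from a Kurosh theorem, proved for virtually free groups in \cite[Thm. 1.3]{JSZ}.

\begin{teo}\label{kurosh}
Let $G$ be as in Theorem~\ref{main}, and let $\widehat G\le P=L\amalg K$. Then
\[G=G_1*\dots*G_r*F,\]
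where $F$ is free and the $G_i$ represent the $G$-conjugacy classes of non-trivial subgroups of the form $G\cap{}^gL$ or $G\cap{}^gK$ with $g\in P$.
\end{teo}

This also characterizes free factors. In \cite[Thm. 1.4]{JSZ} they are detected for LERF groups in $\mathcal C$, provided that they have at most one end or lie in a vertex group.

\begin{cor}\label{factors}
Let $G$ and $G'$ be as in Theorem~\ref{main}.
\begin{enumerate}[(i)]
\item A subgroup $H\le G$ is a free factor if and only if it is closed in the profinite topology and $\overline H$ is a free profinite factor of $\widehat G$.
\item If $\widehat G\simeq\widehat{G'}$, then the Grushko decompositions of $G$ and $G'$ have free parts of the same rank, and their remaining factors can be matched so that corresponding factors have isomorphic completions.
\end{enumerate}
\end{cor}

Free groups are known to be profinitely rigid among limit groups and among certain groups with abelian hierarchies \cite{Wi18,Mo}. Our method gives the following stronger property for special groups.

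\begin{teo}\label{cdp}
Let $G$ be virtually compact special. If $\cd_p(U)\le1$ for some prime $p$ and some open subgroup $U\le\widehat G$, then $G$ is virtually free.
\end{teo}

We give two applications. For a set of primes $\pi$, let $a_\pi$ denote the $\pi$-part of an element $a$ of a profinite group. The first application is the Baby Remeslennikov Conjecture \cite[Conj. 1]{JSZ}.

\begin{cor}\label{baby}
Let $F$ be a finitely generated free group.
\begin{enumerate}[(i)]
\item Let $1\ne a\in F$ not be a proper power, and let $\pi$ be a non-empty proper set of primes. If $\widehat F/\overline{\ncl{a_\pi}}$ is projective, then $a$ is primitive.
\item A residually finite one-relator group $G$ with $\widehat G\simeq\widehat F$ is isomorphic to $F$.
\end{enumerate}
\end{cor}

As in \cite{GJ,JSZ}, a splitting of $\widehat G$ gives a derivation to a free profinite module. We show that such derivations are inner on one-ended malnormal graphs of free groups, by constructing periodic solutions of a system of linear equations. This takes the place of surface subgroups. The general case is reduced to this one by Dehn filling.

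Section~\ref{sect:prelim} collects preliminaries. In Section~\ref{sect:faces} we give a local criterion for free indecomposability and show that it survives fillings. The periodic solutions are constructed in Section~\ref{sect:periodic}, and Section~\ref{sect:comb} derives a combination theorem. Theorems~\ref{main} and~\ref{kurosh} are proved in Section~\ref{sect:detect}, and Theorem~\ref{cdp} in Section~\ref{sect:proj}. Section~\ref{sect:further} records what remains open.

\section{Preliminaries}\label{sect:prelim}

\subsection{Notation}

Groups act on trees without inversions, and $G_x$ is the stabilizer of $x$. An action is \emph{cofinite} if it has finitely many orbits. A cofinite action on a tree without leaves is minimal. A \emph{direction} at a vertex is an oriented edge that starts there.

A \emph{free splitting} is an action on a tree with trivial edge stabilizers. It is \emph{trivial} if the whole group fixes a vertex. A \emph{decomposition} of $G$ is a cofinite action on a tree with finitely generated vertex and edge stabilizers. We call it \emph{efficient} if $G$ is residually finite, the edge stabilizers are closed, and $\overline{G_v}=\widehat{G_v}$ for all vertices $v$. Bars denote closures in $\widehat G$. Recall that $\overline H=\widehat H$ if $H$ is a free factor or, more generally, a virtual retract.

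``For small $U$'' means for all open normal subgroups $U$ contained in a suitable open subgroup. An object is \emph{periodic} if a subgroup of finite index fixes it. Throughout, $p$ is a prime.

\subsection{Actions on profinite trees}

A \emph{test action} of a profinite group $\Pi$ is a continuous action on a profinite tree $\T$ such that $E(\T)$ is closed and $\Pi$ acts freely on it. The action of a free profinite product on its standard tree is an example, and test actions restrict to closed subgroups. A subgroup is \emph{elliptic} if it fixes a vertex of $\T$. We reserve this word for $\T$. We use the following facts \cite[Sec. 4.1]{Ri}.
\begin{enumerate}[(T1)]
\item Finite subgroups are elliptic, and a non-trivial elliptic subgroup fixes exactly one vertex. Hence normalizers of non-trivial elliptic subgroups are elliptic, and so are virtually elliptic subgroups.
\item If a closed normal subgroup $N$ is topologically generated by elliptic subgroups, then $\Pi/N$ has a test action on $N\backslash\T$.
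\end{enumerate}
Compactness gives one more.
\begin{enumerate}[(T1)]\setcounter{enumi}{2}
\item Suppose that every small $U$ contains a subgroup $N$ as in (T2) such that $H$ fixes a vertex of $N\backslash\T$. Then $H$ is elliptic.
\end{enumerate}

\begin{defn}
Let $H\le\Pi$. An \emph{elliptic splitting} of $H$ is a free splitting with elliptic vertex stabilizers. We call $H$ \emph{tame} if it has an elliptic splitting in which every elliptic subgroup of $H$ fixes a vertex.
\end{defn}

Subgroups of tame groups are tame. Our aim is to show that the groups in Theorem~\ref{main} are tame for every test action of their completions.

\begin{lem}\label{collapse}
Let $H\le\Pi$ act on a tree with elliptic vertex stabilizers. Collapsing the edges with non-trivial stabilizer gives an elliptic splitting.
\end{lem}
\begin{proof}
By (T1), all vertex stabilizers in a collapsed component fix the same unique vertex of $\T$. The stabilizer of the component fixes it too.
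\end{proof}

\subsection{Derivations}

Given a test action, there is an exact sequence
\[0\to\Lambda=\FF{E(\T)}\to\FF{V(\T)}\to\F\to0.\]
Fix a vertex $\xi_0$, and define a derivation $d\colon\Pi\to\Lambda$ by $d(g)=g\xi_0-\xi_0$. It is inner on elliptic subgroups. The free action of a closed subgroup $M$ on $E(\T)$ has a continuous section \cite[Lem. 5.6.5]{RZ}, so $\Lambda$ is a direct product of copies of $\FF M$. In particular, $\Lambda^M=0$ if $M$ is an infinite pro-$p$ group.

\begin{lem}\label{inner}
If $d$ is inner on $H$ and $p^\infty$ divides $|\overline H|$, then $H$ is elliptic. In particular, closed subgroups isomorphic to $\Z_p\rtimes\Z_p$ are elliptic.
\end{lem}
\begin{proof}
There is an $H$-invariant $\mu\in\FF{V(\T)}$ of augmentation $1$. A Sylow $p$-subgroup $M$ of $\overline H$ therefore has a fixed point in every finite quotient of the $M$-space $V(\T)$. So it fixes a vertex $\xi$. Then $\mu-\xi\in\Lambda^M=0$, and $H$ fixes $\xi$. A group $M\simeq\Z_p\rtimes\Z_p$ is a Poincar\'e duality pro-$p$ group of dimension $2$, so $\HH^1_{\mathrm{ct}}(M,\FF M)=0$ and $d$ is inner on $M$.
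\end{proof}

\begin{teo}[{\cite[Cor. IV.2.8, Rem. IV.2.9]{DD}}]\label{DD}
Given a derivation from a group $G$ to a projective $\F[G]$-module, there is a $G$-tree with finite edge stabilizers in which a subgroup fixes a vertex exactly when the derivation is inner on it.
\end{teo}

\begin{lem}\label{index}
If $G\le\Pi$ has a tame subgroup $G_0$ of finite index, then $G$ is tame.
\end{lem}
\begin{proof}
We may take $G_0$ normal. Let $S$ be a splitting that witnesses its tameness. It defines a derivation $G_0\to\F[E(S)]$ that is inner exactly on the elliptic subgroups. Shapiro's lemma gives a derivation from $G$ to the induced module, which is free. Its class restricts on $G_0$ to the sum of the $G$-conjugates of the original class. So in the tree of Theorem~\ref{DD}, a subgroup $H$ fixes a vertex if and only if $H\cap G_0$ is elliptic, that is, if and only if $H$ is elliptic. Apply Lemma~\ref{collapse}.
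\end{proof}

The next lemma repeats the argument of \cite[Thm. 4.1]{JSZ}.

\begin{lem}\label{vfree}
Let $G$ be finitely generated and virtually free, with a test action of $\widehat G$, and let $w\in G$ be elliptic. Then $w$ fixes a vertex in some elliptic splitting of $G$.
\end{lem}
\begin{proof}
Let $F\le G$ be free of finite index. The module $\FF{\widehat F}$ is flat over $\F[F]$ by \cite[Prop. 5.3]{GJ}. Since $\F[F]$ is a free ideal ring, products of flat modules are flat, and flat modules are direct unions of free modules \cite[Prop. 2.3.21]{Co}. The $G$-module $\Lambda$ is induced from a product of copies of $\FF{\widehat F}$, so it is a direct union of free $\F[G]$-modules. One of these contains $d(G)$ and an element $\lambda$ with $d(w)=(w-1)\lambda$. In the tree of Theorem~\ref{DD}, $w$ fixes a vertex, and the vertex stabilizers are elliptic by (T1) and Lemma~\ref{inner}. Apply Lemma~\ref{collapse}.
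\end{proof}

\subsection{Special groups}

A group is \emph{compact special} if it is the fundamental group of a compact special cube complex $X$. Such a complex admits a local isometry to the Salvetti complex of a right-angled Artin group. The fundamental groups of its hyperplanes and of its connected locally convex subcomplexes are virtual retracts \cite{HW}. The next statement combines the combination theorem \cite{BF,Ka}, Wise's hierarchy theorem \cite[Thm. 13.3]{Ws21} and the separability of quasiconvex subgroups \cite{HW}.

\begin{teo}\label{wise}
Let $G$ have a decomposition whose vertex stabilizers are hyperbolic and virtually compact special, with the incident edge stabilizers quasiconvex in them. Suppose that all sufficiently long segments have finite stabilizers. Then $G$ is hyperbolic and virtually compact special, and the decomposition is efficient.
\end{teo}

\section{Free faces and fillings}\label{sect:faces}

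\subsection{Unfolding}

Let $A$ be a finitely generated group with a conjugation-invariant family of subgroups, called \emph{parabolic}. If no family is specified, only the trivial subgroup is parabolic. Let $J$ be a cofinite $A$-set whose stabilizers $A_j$ are non-trivial and finitely generated.

For a free splitting $S$ of $A$, let $S_j$ be the minimal subtree of $A_j$. The \emph{weight} $\wt(\epsilon)$ of an edge is the number of $j$ with $\epsilon\subset S_j$. It is finite, because the pairs $(\epsilon,j)$ with $\epsilon\subset S_j$ form finitely many orbits and $A$ acts freely on edges. Freeness also gives the following.
\begin{equation}\label{howson}
\parbox{0.85\textwidth}{If $B,B'\le A$ act cofinitely on two sets of edges, then $B\cap B'$ acts cofinitely on their intersection.}
\end{equation}
Indeed, two edges in the same $B$-orbit and the same $B'$-orbit differ by an element of $B\cap B'$. Only finitely many orbits of pairs $(j,j')$ share an edge. So if $A_j\cap A_{j'}$ fixes a vertex of $S$ whenever $j\ne j'$, then the trees $S_j\cap S_{j'}$ have uniformly bounded diameter.

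A \emph{free face} of $(A,J)$ is an edge of weight at most $1$ in a minimal free splitting in which the parabolic subgroups fix vertices. When $A$ is a vertex stabilizer of a decomposition, $J$ is always the set of incident edges with non-trivial stabilizer.

The next three lemmas are versions of the theorems of Shenitzer and Swarup; see \cite{DF,To}, and \cite{SS} for a related statement about halfspaces.

\begin{lem}\label{unfold}
Let $T$ be a decomposition of $G$. Let $\PP$ be a conjugation-invariant family of subgroups, and call the subgroups of its members parabolic. Then $G$ has a free splitting in which every non-trivial vertex stabilizer $H$, called a \emph{piece}, has a decomposition with these properties.
\begin{enumerate}[(i)]
\item The edge stabilizers are non-trivial. The vertex stabilizers are free factors of those of $T$ and have no free faces.
\item Each edge $e$ lies over an edge $e_0$ of $T$, with $H_e\le G_{e_0}$. For $Q\in\PP$, the group $H_e\cap Q$ is trivial or equal to $G_{e_0}\cap Q$.
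\item If $e\ne e'$ lie over the same edge, then $H_e\cap H_{e'}=1$, and no member of $\PP$ meets both $H_e$ and $H_{e'}$ non-trivially.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $G_v$ has a free face in a splitting $S$. Collapse the other edge orbits of $S$, and equivariantly replace $v$ by $S$. If the stabilizer of an edge at $v$ fixes a vertex of $S$, attach the edge to such a vertex. If the weight is $0$, this defines a new tree.

If the weight is $1$, the subtrees $S_e$ of the remaining edges $e=vv'$ partition the edges of $S$. Replace each such $e$ by edges that join its other end to all vertices of $S_e$, and delete the edges of $S$. The result is again a tree. Each group $G_v\cap Q$ fixes a vertex of $S$, so (ii) and (iii) hold for the new edges.

By Grushko's theorem, either move decreases $\sum_v\max(0,2\rk G_v-1)$, where $v$ runs over the vertex orbits. So the process stops. Now collapse all edges with non-trivial stabilizer.
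\end{proof}

\begin{lem}\label{cyclic}
Suppose that all $A_j$ are cyclic and $(A,J)$ has a free face. Then either $A=A_j\simeq\Z$ for some $j$, or $A$ has a non-trivial free splitting in which all $A_j$ and all parabolic subgroups fix vertices.
\end{lem}
\begin{proof}
Collapse the other edge orbits to obtain $S$. If the weight is $0$, we are done. Otherwise the free face lies on a single line $S_j$, on which $A_j\simeq\Z$ acts freely. Join each $i\in Aj$ to all vertices of $S_i$, and delete the edges of $S$. This is a free splitting, and it is trivial only if $A=A_j$.
\end{proof}

\begin{lem}\label{leaf}
Let $T$ be a decomposition of $G$ with non-trivial edge stabilizers, in which no vertex stabilizer has a free face. Then every free splitting $S$ of $G$ is trivial.
\end{lem}
\begin{proof}
Fix an edge $\epsilon$ of $S$. The vertices and edges $x$ of $T$ such that $\epsilon$ lies in the minimal subtree of $G_x$ form a finite forest. A vertex $v$ of valence at most $1$ in this forest would make $\epsilon$ a free face of $G_v$. So the forest is empty for every $\epsilon$, and every $G_v$ fixes a vertex of $S$. Since the edge stabilizers of $T$ are non-trivial, this vertex does not depend on $v$, and $G$ fixes it.
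\end{proof}

\subsection{Whitehead graphs}

For the rest of this section, the parabolic subgroups of $A$ are those that fix a vertex in a given free splitting. Let $S$ be a minimal free splitting with exactly these parabolic subgroups.

The \emph{Whitehead graph} $W_s$ of a vertex $s$ is bipartite. Its vertices are the directions at $s$ and those $j$ for which $S_j$ has an edge at $s$. We join $\eta$ to $j$ if $\eta\subset S_j$. A \emph{simplex} of $W_s$ is the empty set, a vertex, or a pair of adjacent vertices.

A \emph{pocket} consists of a simplex $\Sigma$ and a component $\Omega$ of $W_s\smallsetminus\Sigma$ such that
\begin{itemize}
\item $\Omega$ contains a direction, and some direction at $s$ lies outside $\Omega\cup\Sigma$;
\item the directions in $\Omega\cup\Sigma$ lie in distinct $A_s$-orbits.
\end{itemize}
If $A$ acts freely, the absence of pockets means that each $W_s\smallsetminus\Sigma$ is connected or empty. This is the link condition of Brady and Meier \cite{BM}. Whitehead's method for free products appears in \cite{GH}.

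\begin{lem}\label{taut}
If $(A,J)$ has no free face, then $S$ can be chosen without pockets.
\end{lem}
\begin{proof}
All weights are at least $2$. Choose $S$ to minimize $\sum(2\wt(\epsilon)-3)$, summed over the edge orbits, and suppose that it has a pocket at $s$. The translates of the set of directions of $\Omega$ are pairwise disjoint. So we may equivariantly detach these directions from $s$, attach them to a new vertex $s'$ with trivial stabilizer, and join $s'$ to $s$ by a new edge $\omega$. The new tree has no leaves.

If $\Sigma$ contains no direction, then $\wt(\omega)\le1$, a contradiction. So $\Sigma$ contains a direction $\epsilon$. Every minimal subtree that contains $\omega$ also contains $\epsilon$. Equivariantly slide the end $s$ of $\omega$ along $\epsilon$. The result is still a tree without leaves, with the same parabolic subgroups.

If $j\in\Omega$, then all directions of $S_j$ at $s$ were in $\Omega\cup\{\epsilon\}$, so the new minimal subtree of $A_j$ omits $\epsilon$. If $j\notin\Omega\cup\Sigma$, then it omits $\omega$. Thus the new weights of $\epsilon$ and $\omega$ add up to at most the old weight of $\epsilon$ plus $1$. No other weight increases. So the sum has decreased, a contradiction.
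\end{proof}

\subsection{Fillings}

Let $A$ be a subgroup of a profinite group $\Pi$. For an open normal subgroup $U\le\Pi$, let $N$ be the subgroup generated by the parabolic subgroups of $A$ that lie in $U$. Define $N_j\le A_j$ in the same way. Put $A^U=A/N$ and $J^U=N\backslash J$. For other persistence results under Dehn filling, see \cite{GM}.

\begin{pro}\label{fill}
Suppose that $(A,J)$ has no free face and that each $A_j\cap A_s$ is closed in $A_s$ in the topology induced by $\Pi$. For small $U$, the following hold.
\begin{enumerate}[(i)]
\item $A^U$ is virtually free, and $N\cap A_j=N_j\ne A_j$ for all $j$.
\item $(A^U,J^U)$ has no free face.
\item Suppose that, whenever $j\ne j'$, the group $A_j\cap A_{j'}$ is parabolic and at most one $A_s$ meets both $A_j$ and $A_{j'}$ non-trivially. Then the stabilizers of distinct elements of $J^U$ have finite intersection.
\end{enumerate}
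\end{pro}
\begin{proof}
Take $S$ without pockets, and let $m$ be the number of orbits of directions. Since $N$ is generated by subgroups that fix vertices, $S^U=N\backslash S$ is a tree. It is a free splitting of $A^U$ with finite vertex stabilizers $A_s/(A_s\cap U)$. So $A^U$ is virtually free.

Call a vertex of $W_s$ \emph{thin} if its stabilizer in $A_s$ is trivial. Directions are thin, and thin vertices have finite valence. For a direction $\eta$, let $B(\eta)$ be the finite set of vertices reached from $\eta$ by paths of length at most $2m+3$ with thin interior vertices. For small $U$:
\begin{equation}\label{deep}
\text{each $B(\eta)$ injects into $(A_s\cap U)\backslash W_s$.}
\end{equation}
We also require that $U$ contain none of the non-trivial groups $A_s$, $A_j$ or $A_j\cap A_s$.

\smallskip
(i) Suppose that $u\in A_s\cap U$ takes a direction $\eta$ of $S_j$ to another direction of $S_j$. Then $j$ and $u^{-1}j$ are both adjacent to $\eta$, so $u\in A_j$ by \eqref{deep}. Hence the map of trees $N_j\backslash S_j\to S^U$ is locally injective, and so it is an embedding. This proves (i). It also shows that the Whitehead graphs of $S^U$ are the graphs $(A_s\cap U)\backslash W_s$. Neither $S^U$ nor the image of $S_j$ has a leaf, so this image is the minimal subtree of $A_j/N_j$.

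\smallskip
(ii) We first show that $S^U$ has no pocket $(\Sigma,\Omega)$. We may discard from $\Sigma$ the vertices that are not adjacent to $\Omega$. There are at most $m$ directions in $\Omega$. The other vertices of $\Omega$ are thin, since their neighbours lie in distinct orbits. By \eqref{deep}, the subgraph spanned by $\Omega\cup\Sigma$ lifts isomorphically to $W_s$, and the lift contains all neighbours of the lift of $\Omega$. Some direction lies outside the lift. So it is a pocket of $S$, a contradiction.

Now suppose that $A^U$ has a free face $\epsilon'$ in a splitting $S'$. Then $\epsilon'$ lies in no $S'_j$, except possibly for one index $j_0$. Choose an equivariant map $\phi\colon V(S^U)\to V(S')$ and a half-tree $\mathfrak s$ bounded by $\epsilon'$. Let $c$ be the indicator function of $\phi^{-1}(\mathfrak s)$. It changes value along finitely many edges only, so it assigns a value to each end of $S^U$. Both values occur, since $\epsilon'$ lies on an axis. For $j\ne j_0$, the function $c$ is constant on all but finitely many vertices of $S^U_j$, because $\phi(S^U_j)$ is cofinite under the stabilizer of $j$ and $\epsilon'\not\subset S'_j$. So $c$ is constant on the ends of $S^U_j$.

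Let $Y$ be a minimal non-empty finite subtree such that $c$ is constant on the ends of each component of $S^U\smallsetminus Y$. If $Y$ is a vertex, call it $s$. Otherwise, let $s$ be a leaf of $Y$, and let $\epsilon$ be the direction at $s$ that points into $Y$. We choose the leaf so that $S^U_{j_0}$ either contains $\epsilon$ or has no edge at $s$. This is possible: if the condition fails at one leaf, then $S^U_{j_0}$ misses the others. Let $\Sigma$ be the simplex formed by whichever of $\epsilon$ and $j_0$ are present in $W_s$.

Every direction at $s$ other than $\epsilon$ has a well-defined value, and by minimality both values occur. Ends of both values lie beyond $\epsilon$. Replacing $\mathfrak s$ by its complement if necessary, assume $\phi(s)\notin\mathfrak s$. Let $\Omega$ be a component of $W_s\smallsetminus\Sigma$ that contains a direction of value $1$. Then all its directions have value $1$. If $g\ne1$ fixes $s$, then $g\mathfrak s\cap\mathfrak s=\varnothing$, so $g$ takes ends of value $1$ to ends of value $0$. Hence $g$ takes no direction of $\Omega\cup\Sigma$ into $\Omega$. Thus $(\Sigma,\Omega)$ is a pocket, a contradiction.

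\smallskip
(iii) Let $\ell$ bound the diameters of the trees $S_j\cap S_{j'}$. Let $\gamma$ be a reduced path in the intersection of the minimal subtrees of two distinct elements of $J^U$. Call a vertex of $\gamma$ \emph{double} if its stabilizer meets the stabilizers of both elements non-trivially.

A subpath without double interior vertices lifts to some $S_j\cap S_{j'}$. Indeed, suppose that it has been lifted up to a vertex $s$, with $A_j\cap A_s=1$, say. Lift the next edge into $S_j$. This lift lies in $S_{j''}$ for some $j''\in Nj'$, and $j''=j'$ by \eqref{deep}. So such a subpath has length at most $\ell$, and at most one of its ends is double. Therefore $\gamma$ has at most one double vertex, and its length is at most $2\ell$. An infinite intersection of stabilizers would contain an element of infinite order, whose axis would lie in both subtrees. This proves (iii).
\end{proof}

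\begin{cor}\label{tame}
Let $G$ be finitely generated and residually finite, with a test action of $\widehat G$. If $G$ has an elliptic splitting, then $G$ is tame.
\end{cor}
\begin{proof}
Choose an elliptic splitting $S$ that minimizes $q+2t$. Here $q$ is the number of conjugacy classes of non-trivial vertex stabilizers, and $t$ is the first Betti number of $G\backslash S$. It suffices to show that every elliptic element $w$ fixes a vertex of $S$, since a subgroup consisting of such elements fixes a vertex.

Suppose that $w$ does not. Call a subgroup parabolic if it fixes a vertex of $S$. Among the free splittings in which $w$ and the parabolic subgroups fix vertices, choose $S_1$ so that the vertex stabilizer $A$ containing $w$ has least rank. Refining $S_1$ by means of $S$, we may assume that the vertex stabilizers not conjugate to $A$ are parabolic.

We claim that $A$ is elliptic. This is clear if $A=\langle w\rangle$. Otherwise $(A,A/\langle w\rangle)$ has no free face, by Lemma~\ref{cyclic} and the choice of $A$. By Proposition~\ref{fill}, for small $U$ the virtually free group $A^U$ has no non-trivial free splitting in which $w$ fixes a vertex. Since $\overline A=\widehat A$, its completion has a test action on $\overline N\backslash\T$. By Lemma~\ref{vfree} it fixes a vertex there, so $A$ is elliptic by (T3).

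Thus $S_1$ is an elliptic splitting. By the Kurosh theorem, each of its non-trivial vertex stabilizers is a free product of $a$ non-trivial vertex stabilizers of $S$ and a free group of rank $b$. We have $a+2b\ge1$ always, and $a+2b\ge2$ for $A$. So $q+2t$ is smaller for $S_1$, a contradiction.
\end{proof}

\section{Malnormal graphs of free groups}\label{sect:periodic}

In this section we construct the periodic solutions. The overall plan follows the gluing arguments for subgroup separability of Gitik and Wise \cite{Gi,Ws21}, with linear equations in place of subgroups. The first lemma is a counting argument in the style of Leighton \cite{Le}.

\begin{lem}\label{periodic}
Let $G$ act cofinitely on a tree $T$. Attach equivariantly to each vertex and edge $x$ a finite non-empty affine $\F$-space $\Psi_x$, with surjective affine maps $\Psi_v\to\Psi_e$ for $v\in e$. Suppose that $G$ has a subgroup $G_1$ of finite index such that each $G_1\cap G_x$ acts trivially on $\Psi_x$. Then every element of every $\Psi_v$ belongs to a periodic compatible family $(\psi_x)_{x\in T}$.
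\end{lem}
\begin{proof}
The spaces and maps descend to the finite graph $\Theta=G_1\backslash T$. Let $n$ be a common multiple of the numbers $|\Psi_v|$. Over each vertex $v$ of $\Theta$ take $n$ points, and label them so that each element of $\Psi_v$ is used equally often. At either end of an edge $e$, each element of $\Psi_e$ is induced by exactly $n/|\Psi_e|$ points. Matching points that induce the same element gives a finite covering $\Theta'\to\Theta$ with compatible labels.

The map $T\to\Theta$ lifts to $\Theta'$, and we may prescribe the lift at one vertex. There are finitely many lifts, so each one is periodic. Pull back the labels.
\end{proof}

Here is a consequence. Let a group act freely and cofinitely on a tree. Let $Z$ be an invariant affine space of functions on the edges, with values in finite-dimensional $\F$-spaces, defined by conditions of bounded radius. Then \emph{periodic elements are dense in $Z$}. To see this, apply the lemma to the restrictions of $Z$ to the balls of a large radius and to the intersections of adjacent balls.

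\begin{teo}\label{base}
Let $G$ be residually finite, with a decomposition $T$ whose vertex stabilizers are free and satisfy $\overline{G_v}=\widehat{G_v}$. Suppose that $G_e\cap G_{e'}=1$ for distinct edges $e,e'$. Then $G$ is a free product of a free group and finitely many groups $H$ such that $p^\infty$ divides $|\widehat H|$ and $\HH^1(H,\FF{\widehat H})=0$.
\end{teo}
\begin{proof}
The hypotheses pass to the pieces of Lemma~\ref{unfold}. So assume that $G$ is a piece. Its edge stabilizers are non-trivial and there are no free faces. In particular, $T$ has an edge, and $p^\infty$ divides each $|\overline{G_e}|$.

Let $C$ be the module of periodic functions $G\to\F$. Its dual is $\FF{\widehat G}$, so it suffices to prove $\HH_1(G,C)=0$. We have $\HH_0(G_e,C)=0$, because $p^\infty$ divides $|\overline{G_e}|$. By the Mayer--Vietoris sequence, we must show that the map
\[\bigoplus_{e\in E(G\backslash T)}\HH_1(G_e,C)\to\bigoplus_{v\in V(G\backslash T)}\HH_1(G_v,C)\]
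is surjective.

Using Lemma~\ref{taut}, choose equivariantly a free $G_v$-tree $S_v$ without pockets for each $v$. Let $S_{v,e}$ be the minimal subtree of $G_e$. A \emph{cycle} on a locally finite tree is an antisymmetric $\F$-valued function on the oriented edges whose sum over the directions at each vertex is zero. The cycles on $S_{v,e}$ form the space $Z_e=\HH_1(G_e,\F^{G_e})$, which does not depend on the endpoint $v$. Surjectivity now reads as follows. Given a periodic family $(f_v)_{v\in V(T)}$ of cycles on the trees $S_v$, we need a periodic family $z_e\in Z_e$, $e\in E(T)$, with
\begin{equation}\label{eq}
\sum_{e\ni v}\pm z_e=f_v\qquad\text{for all }v.
\end{equation}
The sum is finite on each edge of $S_v$, and the signs come from an orientation of $T$. Let $G_0$ be a subgroup of finite index that fixes $(f_v)$.

Let $\ell$ bound the diameters of the trees $S_{v,e}\cap S_{v,e'}$ for $e\ne e'$. Periodic cycles are dense in $Z_e$. So we can choose equivariantly finite $G_e$-invariant subspaces $\Phi_e\le Z_e$ with this property: for either endpoint $v$, every cycle on $S_{v,e}$ agrees on any given ball of radius $\ell+1$ with some element of $\Phi_e$.

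\begin{claim}
Given $v$, an edge $e_0\ni v$ and $\varphi\in\Phi_{e_0}$, the equation \eqref{eq} at $v$ has a solution with $z_{e_0}=\varphi$ and $z_e\in\Phi_e$ for all $e\ni v$.
\end{claim}
\begin{proof}
We absorb the signs into the $z_e$. Fix a vertex $o\in S_{v,e_0}$, and let $\rho_e$ be the vertex of $S_{v,e}$ nearest to $o$. We treat the vertices $s$ of $S_v$ in order of their distance from $o$. Treating $s$ means defining all $z_e$ on the edges at $s$, so that they satisfy the cycle condition at $s$ and add up to $f_v$ on these edges.

The cycle $z_{e_0}=\varphi$ is fixed from the start. For $e\ne e_0$, consider the moment when all vertices of $S_{v,e}$ within distance $\ell$ of $\rho_e$ have been treated. The values obtained extend to a cycle, as $S_{v,e}$ has no leaves. We then fix $z_e$ to be an element of $\Phi_e$ with these values.

Accordingly, call $e$ \emph{committed} at $s\in S_{v,e}$ if $e=e_0$ or the distance from $\rho_e$ to $s$ exceeds $\ell$. At most one $e$ is committed at $s$, since two such subtrees would share the last $\ell+1$ edges of $[o,s]$. If $s\ne o$, a committed subtree contains the direction $\epsilon$ from $s$ towards $o$. So $\epsilon$ and the committed edge, as far as they exist, form a simplex $\Sigma$ of $W_s$.

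The values $z_e(\eta)$, for directions $\eta$ at $s$, are labels on the edges of $W_s$. They must add up to $0$ at each vertex $e$ and to $f_v(\eta)$ at each vertex $\eta$. The labels already prescribed are those on edges meeting $\Sigma$, and they satisfy the equations of $\Sigma$. On a connected bipartite graph, prescribed sums at the vertices can be realized whenever their totals over the two classes agree. Here $W_s\smallsetminus\Sigma$ is connected or empty, and the totals agree because $f_v$ is a cycle. So $s$ can be treated.
\end{proof}

The solutions at $v$ with all $z_e\in\Phi_e$ form an affine space, invariant under $G_0\cap G_v$. Since $\Phi_e$ is finite, there is an $r$ such that its elements are determined by their restrictions to any ball of radius $r$. So membership of $\Phi_e$ can be tested on balls of radius $r+1$, and periodic solutions are dense. By the claim, every $\varphi\in\Phi_{e_0}$ therefore occurs in a periodic solution.

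There are finitely many orbits of pairs $(e_0,\varphi)$. The orbits of finitely many periodic solutions thus span a finite $(G_0\cap G_v)$-invariant affine space $\Psi_v$ of solutions that maps onto every $\Phi_e$. Choose these spaces $G_0$-equivariantly, and put $\Psi_e=\Phi_e$. Since $\overline{G_v}=\widehat{G_v}$, Lemma~\ref{periodic} applies to the action of $G_0$ on $T$. It gives a periodic solution of \eqref{eq}.
\end{proof}

\section{A combination theorem}\label{sect:comb}

In this section, $G$ is finitely generated and residually finite, and a test action of $\widehat G$ is fixed. Our goal is the following.

\begin{teo}\label{comb}
Let $T$ be an efficient decomposition of $G$ with tame vertex stabilizers. Suppose that the pairs of distinct edges $e,e'$ for which $G_e\cap G_{e'}$ is not elliptic form finitely many orbits. Then $G$ is tame.
\end{teo}

We begin with a special case. Let $\PP$ be a conjugation-invariant family of elliptic subgroups with pairwise trivial intersections. Call a subgroup $A$ \emph{$\PP$-free} if it has a free splitting whose non-trivial vertex stabilizers are exactly the non-trivial groups $A\cap Q$, $Q\in\PP$. This property passes to subgroups.

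\begin{pro}\label{strong}
Let $T$ be a decomposition of $G$ with closed edge stabilizers and $\PP$-free vertex stabilizers. Suppose that, for any two distinct edges $e,e'$,
\begin{enumerate}[(1)]
\item $G_e\cap G_{e'}$ is trivial or lies in a member of $\PP$;
\item at most one member of $\PP$ meets both $G_e$ and $G_{e'}$ non-trivially.
\end{enumerate}
Then $G$ is tame.
\end{pro}
\begin{proof}
By Corollary~\ref{tame}, it suffices to show that each piece $H$ of Lemma~\ref{unfold} is elliptic. Parts (ii) and (iii) of that lemma show that the decomposition of $H$ satisfies (1) and (2), and that each $H_e\cap Q$ is closed in $Q$. So all of Proposition~\ref{fill} applies at every vertex.

Let $U$ be small. Let $N$ be the subgroup generated by all $H_v\cap Q\cap U$, and put $H^U=H/N$. By Proposition~\ref{fill}(i), $H^U$ is the fundamental group of the graph of the virtually free groups $H_v^U$, with non-trivial edge groups $H_e^U$. By (ii) and Lemma~\ref{leaf}, all its free splittings are trivial. Since $\overline H=\widehat H$, its completion has a test action on $\overline N\backslash\T$.

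By (iii), the stabilizers of distinct edges have finite intersection. So, by Theorem~\ref{wise}, $H^U$ has a torsion-free subgroup of finite index that satisfies the hypotheses of Theorem~\ref{base}. By Lemma~\ref{inner}, this subgroup has an elliptic splitting. Hence $H^U$ is tame, by Corollary~\ref{tame} and Lemma~\ref{index}. Having no non-trivial free splitting, it fixes a vertex of $\overline N\backslash\T$. So $H$ is elliptic by (T3).
\end{proof}

The next lemma lets us discard finitely many orbits of pairs of edges.

\begin{lem}\label{steps}
Let $T$ be an efficient decomposition of $G$, and let $\mathcal B$ be a cofinite $G$-set of pairs of distinct edges. Then some subgroup $G_0$ of finite index is obtained from the groups $G_0\cap G_v$ in finitely many steps of the following kind. Each step produces a subgroup $H$ with $\overline H=\widehat H$ and an efficient decomposition of $H$. The vertex stabilizers of this decomposition have been obtained before. Its edges are edges of $T$, and no two of them form a pair in $\mathcal B$.
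\end{lem}
\begin{proof}
The edge stabilizers are closed, so there is a normal subgroup $G_0$ of finite index with $e'\notin G_0e$ for all $(e,e')\in\mathcal B$. Build the graph of groups $G_0\backslash T$ one edge at a time. Let $H$ run over the fundamental groups of the connected subgraphs that appear, each split along its last edge.

It remains to check that $\overline H=\widehat H$. Consider, for small $U$, the graph of finite groups $(G_0\cap G_x)/(G_x\cap U)$. Its fundamental group is a virtually free quotient of $G_0$. By efficiency, any given finite quotient of $H$ factors, for small $U$, through the finitely generated subgroup carried by the corresponding subgraph. Now apply M.~Hall's theorem.
\end{proof}

For a segment $\sigma$ of $T$ with at least one edge, put
\[\Delta_\sigma=\{\xi\in V(\T): G_e\cap G_\xi\ne1\text{ for all edges }e\subset\sigma\}.\]
Call $\sigma$ \emph{linked} if $|\Delta_\sigma|\ge2$. We write $G_\sigma$ for its pointwise stabilizer.

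\begin{lem}\label{linked}
Let $T$ be a decomposition of $G$ with tame vertex stabilizers, such that $G_e\cap G_{e'}$ is elliptic for all distinct edges. Then there are finitely many orbits of linked segments.
\end{lem}
\begin{proof}
Let $S_v$ be a splitting that witnesses the tameness of $G_v$. We identify its vertices with non-trivial stabilizer with vertices of $\T$. For $e\ni v$, the set $\Delta_e$ then lies in the minimal subtree $S_{v,e}$.

We first show that, for each $n$, the pairs $(\sigma,\xi)$ with $\sigma$ linked of length $n$ and $\xi\in\Delta_\sigma$ form finitely many orbits. This is clear for $n=1$. Suppose that it holds for $n$, and let $\sigma$ end at $v$. Let $Y$ be the convex hull of $\Delta_\sigma$ in $S_v$. Then $G_\sigma$ acts cofinitely on $Y$. For $n=1$ this holds because $Y\subset S_{v,e}$. For $n\ge2$ it holds because $G_\sigma$ fixes a vertex of $S_v$ and acts cofinitely on $\Delta_\sigma$.

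If $\sigma e'$ is linked, then $S_{v,e'}$ contains an edge of $Y$. This leaves finitely many $G_\sigma$-orbits of edges $e'$. Every point of $\Delta_{\sigma e'}$ is an endpoint of an edge of $Y\cap S_{v,e'}$. So \eqref{howson} completes the induction.

Now we bound the length. Consider triples $(\tau,\zeta,\zeta')$, where $\tau$ is linked and $\zeta\ne\zeta'$ lie in $\Delta_\tau$, of two types:
\begin{itemize}
\item $\tau$ has length $3$ and $G_\tau=1$;
\item $\tau$ has length $2$ and $G_\tau\ne1$ fixes $\zeta$.
\end{itemize}
By the first part they form a finite number $c$ of orbits. Only the identity fixes both $\zeta$ and $\zeta'$, so a given pair $(\zeta,\zeta')$ occurs in at most $c$ such triples.

Let $\sigma$ be linked. By the first type, at most $c$ of its subsegments of length $3$ have trivial stabilizer. Take a subsegment $\sigma'$ that contains none of these. By (T1), the stabilizers of its subsegments of length $2$ all fix one vertex $\zeta$. Choose $\zeta'\in\Delta_\sigma\smallsetminus\{\zeta\}$. By the second type, $\sigma'$ has length at most $c+1$. So the length of $\sigma$ is bounded.
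\end{proof}

\begin{proof}[Proof of Theorem~\ref{comb}]
By Lemmas~\ref{steps} and~\ref{index} and induction on the steps, we may assume that $G_e\cap G_{e'}$ is elliptic for all distinct edges.

For $\xi\in V(\T)$, collapse the edges $e$ of $T$ with $G_e\cap G_\xi\ne1$. This gives a free splitting $T^\xi$ of $G_\xi$. Let $\PP$ consist of the non-trivial vertex stabilizers of all these splittings. Every tame subgroup is $\PP$-free, as we see by blowing up the vertices of its splitting into the trees $T^\xi$. Each non-trivial group $G_e\cap G_\xi$ lies in a member of $\PP$, so condition (1) of Proposition~\ref{strong} holds.

Suppose that a member of $\PP$ fixes $\xi$ and meets both $G_e$ and $G_{e'}$ non-trivially. Then the segment $\sigma$ from $e$ to $e'$ is collapsed to a single vertex of $T^\xi$, so $\xi\in\Delta_\sigma$. This vertex, and hence the member of $\PP$, is determined by $\xi$ and $e$. Thus (2) fails only for the end edges of linked segments, which form a cofinite set $\mathcal B$ by Lemma~\ref{linked}.

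Apply Lemma~\ref{steps} to $\mathcal B$. By induction, each group $H$ that it produces has tame, hence $\PP$-free, vertex stabilizers. So $H$ is tame by Proposition~\ref{strong}, applied with the family $\{H\cap Q:Q\in\PP\}$. Finally $G$ is tame by Lemma~\ref{index}.
\end{proof}

\section{Detecting free products and free factors}\label{sect:detect}

\subsection{Special groups}

\begin{lem}\label{far}
Let $G=\pi_1X$, where $X$ is a compact special cube complex. For all but finitely many orbits of pairs of hyperplanes $\mathfrak h,\mathfrak h'$ of $\widetilde X$, the group $D=G_{\mathfrak h}\cap G_{\mathfrak h'}$ is trivial or centralizes a closed subgroup $\Z_p\le\widehat G$ that lies in a closed subgroup $\Z_p^2$.
\end{lem}
\begin{proof}
Only finitely many orbits of pairs have carriers within a given distance. So assume that a shortest path $\gamma$ between the carriers has more vertices than $X$. Embed $\widetilde X$ convexly in the universal cover of the Salvetti complex of a right-angled Artin group $R$, so that $\gamma$ starts at $1$.

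The hyperplanes that cross $\gamma$ are those that separate the carriers. For $h\in D$, a hyperplane that separates $1$ from $h$ meets the first carrier, so it crosses neither $\gamma$ nor $h\gamma$. It therefore separates $\gamma$ from $h\gamma$, and so crosses every hyperplane that separates the carriers. Thus there is a retract $R_1\times R_2$ of $R$, with factors generated by sets of standard generators, such that $D\le R_1$ and the vertices of $\gamma$ lie in $R_2$.

Two vertices of $\gamma$ lie in the same $G$-orbit. This gives $1\ne g\in G\cap R_2$, which centralizes $D$. If $1\ne h\in D$, then the $p$-parts of $g$ and $h$ generate $\Z_p^2$, because right-angled Artin groups are residually torsion-free nilpotent. The $p$-part of $g$ generates the required subgroup.
\end{proof}

\begin{teo}\label{special}
A virtually compact special group is tame for every test action of its profinite completion.
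\end{teo}
\begin{proof}
By Lemma~\ref{index}, we may assume $G=\pi_1X$ with $X$ compact special. We use induction on the number of edges of $X$. Cutting along a hyperplane gives a decomposition whose vertex groups come from smaller locally convex subcomplexes. Vertex and edge groups are virtual retracts, so the decomposition is efficient and its vertex groups are tame. The groups $D$ of Lemma~\ref{far} are elliptic, by Lemma~\ref{inner} and (T1). So Theorem~\ref{comb} applies.
\end{proof}

\subsection{The class $\mathcal C$}

Without LERF the decomposition need not be efficient. We will pass to small cancellation quotients of the vertex groups instead.

\begin{lem}\label{sc}
Let $F$ be a non-cyclic free group of finite rank. Let $a_1,\dots,a_k$ generate pairwise non-conjugate maximal cyclic subgroups, and suppose that they do not all fix vertices in any non-trivial free splitting of $F$. If all $n_i$ are large, then every free splitting of $\Gamma=F/\ncl{a_1^{n_1},\dots,a_k^{n_k}}$ is trivial.
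\end{lem}
\begin{proof}
By Whitehead's lemma \cite{St}, we may choose a basis in which the classical Whitehead graph of the cyclically reduced words $a_i$ is connected and has no cut vertex. In the Cayley graph of $\Gamma$, call the relator cycles \emph{circles}. Distinct circles overlap in arcs of length at most some $\ell$ that does not depend on the $n_i$. For large $n_i$ the presentation is $C'(1/12)$. So circles are embedded, and by Greendlinger's lemma \cite[Ch. V]{LS} every reduced closed path contains more than three quarters of a circle.

Suppose that $\Gamma$ has a non-trivial minimal free splitting. The preimage of a half-tree under an orbit map is an infinite, coinfinite set $Y\subset\Gamma$ with finite edge boundary $\delta Y$. Change $Y$ by a finite set so as to minimize $|\delta Y|$, and call the edges of $\delta Y$ \emph{cut}. At most half of the edges at any vertex are cut.

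We first bound the number of cut edges near a circle $\sigma$. Its stabilizer is finite and cyclic, so it fixes a vertex of the splitting. Replacing $Y$ by its complement if necessary, we get that $Y\cap gY$ is finite for each $g\ne1$ in this stabilizer. We have
\[|\delta(Y\smallsetminus gY)|+|\delta(gY\smallsetminus Y)|=|\delta Y|+|\delta(gY)|-2\nu,\]
where $\nu$ counts the edges from $Y\cap gY$ to the complement of $Y\cup gY$. Minimality forces $\nu=0$. So each orbit of oriented edges under the stabilizer contains at most one edge that leaves $Y$. Hence there is a constant $c$, independent of the $n_i$, that bounds both the number of cut edges on $\sigma$ and the number of vertices of $\sigma$ that meet a cut edge.

If $\sigma$ contains cut edges, they divide it into arcs, possibly single vertices, that lie alternately in $Y$ and outside it. Choose one of the two classes with total length at most $|\sigma|/2$, and call its members \emph{connecting arcs}. Each cut edge on $\sigma$ adjoins exactly one connecting arc, which leads to another cut edge.

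We construct an infinite reduced path in steps. Suppose that we have arrived, along an edge $\epsilon$, at a vertex $x$ that meets a cut edge other than $\epsilon$. Some edge at $x$ other than $\epsilon$ is not cut. Since the Whitehead graph has no cut vertex, some circle turns at $x$ from a cut edge $\eta\ne\epsilon$ to an uncut edge other than $\epsilon$. Traverse the connecting arc of this circle that adjoins $\eta$, first crossing $\eta$ if necessary. This step has positive length, does not begin with $\epsilon$, and ends in the same situation.

All steps end in a finite set, so the path contains a reduced closed subpath. It therefore traverses an arc $\alpha$ of some circle $\sigma$ with $\frac34|\sigma|<|\alpha|<|\sigma|$. This arc is made of at most $c+1$ steps or parts of steps. Those taken along other circles have length at most $\ell$ each. Those taken along $\sigma$ lie in its cut edges and connecting arcs. Hence $|\alpha|\le|\sigma|/2+c+(c+1)\ell$, which is false for large $n_i$.
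\end{proof}

Suppose that a decomposition has infinite cyclic edge stabilizers. The \emph{cylinder} of an edge $e$ is the subtree formed by the edges whose stabilizers are commensurable with $G_e$.

\begin{lem}\label{cylinder}
Let $G$ be residually finite, with a test action of $\widehat G$ and a decomposition $T$ with free vertex stabilizers and infinite cyclic edge stabilizers. If the cylinder $Y$ of $e$ is infinite, then $G_e$ is elliptic.
\end{lem}
\begin{proof}
Let $B$ be the stabilizer of $Y$. Edges of $Y$ in the same $G$-orbit are in the same $B$-orbit. So $B$ acts cofinitely on $Y$. It has cyclic vertex stabilizers, and $Y$ is locally finite.

For an open normal subgroup $U\le\widehat G$, let $G[U]$ be the fundamental group of the graph of finite groups $G_x/(G_x\cap U)$. Define $B[U]$ from $Y$ in the same way. The natural map between their Bass--Serre trees is locally injective, so it is an embedding.

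Suppose that all $B[U]$ are finite. Then they are cyclic and $B\backslash Y$ is a tree. So $B$ is residually cyclic, hence abelian, and it is generated by finitely many vertex stabilizers. It then fixes a vertex, and $Y$ is finite, a contradiction. Therefore some $t\in B$ has infinite order in a virtually free quotient $G[U]$, in which $G_e=\langle a\rangle$ has finite image.

We have $ta^mt^{-1}=a^n$ for some non-zero $m,n$. In each finite quotient, $a^m$ and $a^n$ have the same order and so generate the same subgroup. Hence $t$ normalizes the infinite procyclic group $Z=\overline{\langle a^m\rangle}$. If $Z$ has torsion, then $a$ is elliptic by (T1). Otherwise $Z$ has a Sylow subgroup $\Z_q$ for some prime $q$. The $q$-part of $t$ has infinite order in $\widehat{G[U]}$, where the image of $Z$ is finite. So these two generate $\Z_q\rtimes\Z_q$. This group is elliptic by Lemma~\ref{inner}, and so is $a$ by (T1).
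\end{proof}

\begin{teo}\label{classC}
A finitely generated residually finite group $G\in\mathcal C$ is tame for every test action of $\widehat G$.
\end{teo}
\begin{proof}
By \cite[Sec. 2.5 and Lem. 2.6]{JSZ} and Lemma~\ref{index}, we may assume that $G$ has a decomposition $T$ with free vertex stabilizers and cyclic edge stabilizers. By Lemma~\ref{unfold} and Corollary~\ref{tame}, we may further assume that the edge stabilizers are non-trivial and that there are no free faces. We must then show that $G$ is elliptic.

Let $\mathcal A_v$ be the family of maximal cyclic subgroups of $G_v$ that contain an incident edge stabilizer. For small $U$, let $N_v$ be the subgroup generated by the groups $Z\cap U$ with $Z\in\mathcal A_v$ elliptic, and put $\Gamma_v=G_v/N_v$. The exponents $[Z:Z\cap U]$ are large, so $\Gamma_v$ is cyclic or $C'(1/6)$. It is thus hyperbolic and virtually compact special \cite{Ws04,Ag}. By the Dehn filling theorem \cite[Thm. 1.1]{Os}, $Z\cap N_v$ equals $Z\cap U$ for elliptic $Z$ and is trivial for the other $Z\in\mathcal A_v$. Moreover, the images of representatives of the conjugacy classes in $\mathcal A_v$ form an almost malnormal family.

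Let $N$ be generated by all $N_v$. Then $\Gamma=G/N$ has a decomposition with vertex groups $\Gamma_v$ and non-trivial cyclic edge groups. By almost malnormality, a segment with infinite stabilizer lifts to the cylinder of a non-elliptic edge group of $T$. These cylinders have bounded size, by Lemma~\ref{cylinder}. So $\Gamma$ is virtually compact special by Theorem~\ref{wise}. By Theorem~\ref{special}, it is tame for the action on $\overline N\backslash\T$.

We claim that no $\Gamma_v$ has a free face. If $G_v$ is cyclic, then $\Gamma_v$ is finite or equal to $G_v$ with the same incident edges, and the claim is clear. Otherwise $\Gamma_v$ is not cyclic. By Lemma~\ref{cyclic}, a free face would give a non-trivial free splitting of $\Gamma_v$ in which the images of all members of $\mathcal A_v$ fix vertices. As $\Gamma_v$ is residually finite, we can kill suitable large powers of the non-elliptic members so that the quotient still splits non-trivially. This contradicts Lemma~\ref{sc}.

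By Lemma~\ref{leaf}, every free splitting of $\Gamma$ is trivial. So $\Gamma$ fixes a vertex of $\overline N\backslash\T$, and $G$ is elliptic by (T3).
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{kurosh} and~\ref{main}]
Apply Theorem~\ref{special} or Theorem~\ref{classC} to the standard tree of $P$. We obtain a free splitting whose non-trivial vertex stabilizers are the non-trivial groups $G\cap{}^gL$ and $G\cap{}^gK$. This is Theorem~\ref{kurosh}. If $\widehat G=P$ with $L,K\ne1$, then $G$ is neither elliptic nor cyclic, so it is a non-trivial free product.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{limit}]
Limit groups are virtually compact special \cite{Ws21}, so Theorem~\ref{main} applies. One can also use Theorem~\ref{comb} directly, by induction on the level of a limit group $G$ in an iterated extension of centralizers \cite{KM}.

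The induced decomposition of $G$ is efficient, since $G$ is LERF \cite{Wi08}. Its vertex stabilizers are free abelian or of lower level. The non-cyclic abelian ones are elliptic by Lemma~\ref{inner} and (T1), and the cyclic ones are clearly tame. Two edges with non-trivial common stabilizer meet at an abelian vertex. If the stabilizer of this vertex is cyclic, only finitely many edges at it have non-trivial stabilizer. So $G$ is tame, and we conclude as above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{factors}]
(i) A free factor is a retract, so it is closed, and its closure is a free profinite factor. Conversely, $H=G\cap\overline H$ is a free factor by Theorem~\ref{kurosh}.

(ii) Identify $\widehat G$ with $\widehat{G'}$. The Grushko decomposition $G=G_1*\dots*G_r*F$ gives a test action whose non-trivial vertex stabilizers are the conjugates of the $\widehat{G_i}$. Since $G'$ is tame, each of its Grushko factors is conjugate into some $\widehat{G_i}$. By symmetry and (T1), the closures of the factors of $G$ and $G'$ agree up to conjugacy. The quotient by their closed normal closure is $\widehat F$, which determines the free rank.
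\end{proof}

\section{Groups with projective completion}\label{sect:proj}

\begin{proof}[Proof of Theorem~\ref{cdp}]
We may assume that $G=\pi_1X$ is compact special and $\cd_p(\widehat G)\le1$. We show that $G$ is free by induction on the number of edges of $X$. Cutting along a hyperplane gives an efficient decomposition, whose vertex groups are free by induction. Since $\widehat G$ contains no $\Z_p^2$, Lemma~\ref{far} shows that only finitely many orbits of pairs of distinct edges have non-trivial common stabilizer. Torsion-free virtually free groups are free. So by Lemma~\ref{steps} it suffices to show that a group satisfying the hypotheses of Theorem~\ref{base}, with $\cd_p\le1$ for its completion, is free.

Let $H$ be one of the factors in that theorem. Then $\cd_p(\widehat H)\le1$, so the augmentation ideal $I$ of $\FF{\widehat H}$ is a direct summand of a finitely generated free module. Hence $\HH^1(H,I)=0$, and there is $\lambda\in I$ with $h-1=(h-1)\lambda$ for all $h\in H$. Then $1-\lambda$ is a non-zero invariant element of $\FF{\widehat H}$. This is impossible, since $p^\infty$ divides $|\widehat H|$. So no such factor occurs.
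\end{proof}

\begin{proof}[Proof of Corollary~\ref{baby}]
(i) We follow the reduction proposed in \cite[Sec. 3]{JSZ}, with Theorem~\ref{cdp} in place of the missing surface subgroup. Let $\Pi=\widehat F/\overline{\ncl{a_\pi}}$. Choose $p\in\pi$ and a power $k\ge|a|$ of a prime outside $\pi$, with $k>1$. Put $\Gamma=F/\ncl{a^k}$.

The kernel of $\Pi\to\widehat\Gamma$ is generated by subgroups of order prime to $p$. So inflation is injective on $\HH^2$ with $p$-primary coefficients, and $\cd_p(\widehat\Gamma)\le1$. Since $\Gamma$ is virtually compact special \cite{Ws21}, it is virtually free.

Let $B$ be the smallest free factor of $F$ that contains $a$. If $B$ were not cyclic, the free factor $B/\ncl{a^k}$ of $\Gamma$ would be one-ended, by \cite{FKS}; see also \cite[Sec. 3]{JSZ}. So $B=\langle a\rangle$.

(ii) By \cite{Ja}, $G$ is residually-$p$ for all primes $p$, so it is parafree. By \cite{Li}, parafree one-relator groups have negative immersions, and so they are hyperbolic and virtually compact special. Thus $G$ is virtually free by Theorem~\ref{cdp}. It is torsion-free, hence free, and its abelianization determines its rank.
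\end{proof}

\section{Further directions}\label{sect:further}

We do not know whether Theorems~\ref{main} and~\ref{kurosh} hold for all finitely generated residually finite groups. In that generality, Theorem~\ref{kurosh} would answer Remeslennikov's question, because every free profinite group of finite rank embeds in $\Z/2\amalg\Z/3$. A natural intermediate case is that of arbitrary finitely generated subgroups of right-angled Artin groups. Our proof does not cover these groups, since it needs finitely generated edge groups and control of the profinite topology on the vertex groups.

\end{document}
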